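\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Fam}{\mathscr F}
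\newcommand{\Thin}{\mathscr T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fB}{\mathfrak B}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gs}{\widetilde G}

\title{$E_7$ and the failure of the Hasse principle for a positive proportion of plane quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a positive proportion of all plane quartics over $\Q$, ordered by a weighted height, fail the Hasse principle. The curves carry no marked point or other extra structure. We bound the average number of their locally soluble 2-covers by converting these into $E_7$-bundles on the projective line over $\Z$, which we count using Hecke modifications and homogeneous dynamics.
\end{abstract}

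\tableofcontents

\section{Introduction}

\subsection{Statement of results}

This paper concerns the rational points of a random plane quartic. Let $F=\sum a_{ijk}x^iy^jz^k$ be an integral ternary quartic form, and let $C_F\subset\PP^2$ be its zero locus. We say that $C_F$ fails the Hasse principle if it is smooth, has a point over every completion of $\Q$, and has no rational point.

Poonen and Voloch \cite{PV} showed that a positive proportion of plane curves of any degree $\geq4$ are everywhere locally soluble, and conjectured that almost none has a rational point. A positive proportion should therefore fail the Hasse principle. We prove this for quartics, ordered by the weighted height
\[ \hgt_\kappa(F)=\max|a_{ijk}|^{1/(1+\kappa k)}. \]

\begin{theorem}[Theorem \ref{main}]\label{intro1}
There are constants $\kappa_0,c>0$ such that, for every $\kappa\geq\kappa_0$,
\[ \liminf_{X\to\infty}\frac{|\{F:\hgt_\kappa(F)\leq X,\ C_F\text{ fails the Hasse principle}\}|}{|\{F:\hgt_\kappa(F)\leq X\}|}\geq c. \]
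\end{theorem}

The obstruction comes from 2-descent. Let $C$ be a smooth quartic with Jacobian $J$. A \emph{2-cover} of $C$ is a $J[2]$-torsor $C'\to C$ which is geometrically the pullback of $[2]:J\to J$. The 2-Selmer set $\Sel_2(C)$ consists of the everywhere locally soluble 2-covers. If it is empty, then so is $C(\Q)$. We bound the average size of this set by a product of local densities (Theorem \ref{average}), and deduce the following more precise result.

\begin{theorem}[Theorem \ref{main}]
Let $\epsilon>0$, and let $\kappa$ and $X$ be large in terms of $\epsilon$. Among the forms with $\hgt_\kappa(F)\leq X$ there is a subfamily of density $\gg_\epsilon1$, cut out by local conditions, in which every curve is everywhere locally soluble and a proportion at least $1-\epsilon$ have $\Sel_2(C_F)=\emptyset$.
\end{theorem}

Every quartic is counted in Theorem \ref{intro1}, and each of the fifteen coefficients ranges up to a positive power of $X$. However, we do not compute $\kappa_0$, and the method does not reach the unweighted height $\kappa=0$.

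\subsection{Context and method of proof}

Positive proportions of Hasse principle failures are known for plane cubics, by Bhargava \cite{Bh}, and for hyperelliptic curves, by Bhargava, Gross and Wang \cite{BGW}; see also \cite{BSW}. These proofs count orbits in coregular representations. Vinberg representations of types $E_6$ and $E_7$ have been used in the same way to bound Selmer sets and Selmer groups of plane quartics \cite{Th15,RT18,La}. They see only quartics with a rational flex, and these all have a rational point. For individual quartics there are practical descent and Brauer--Manin methods \cite{BL,BC}. We know of no earlier positive-proportion result for the full family of plane curves of any degree greater than $3$.

Our starting point is the paper of Romano and Thorne \cite{RT21}. They view an orbit as an abstract graded Lie algebra built from a theta group, and they produce integral orbits by extending across a closed point of a regular surface. Neither idea needs a vector space. We apply both to a moduli stack.

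Write $q=F(x,y,0)$. The del Pezzo surface $S:w^2=F$ carries a tautological $E_7$-bundle \cite{FM}, and its restriction to the genus-one curve $E:w^2=q$ essentially determines $S$. Using the construction of Lurie and Thorne \cite{Lu,Th16}, we show that a 2-cover of $C_F$ gives a form of this bundle over $\Q$ which is equivariant for $w\mapsto-w$. This is a parahoric bundle on $\PP^1$, ramified at the roots of $q$.

A choice of flags at these roots modifies it to an ordinary $E_7$-bundle on $\PP^1_\Z$. This is usually trivial over $\Q$, but it jumps at certain primes. Such bundles are counted by an Euler product, much as in Kapranov's work on ruled surfaces \cite{Ka}. It remains to count flags over the quartic field $K$ defined by $q$. This leads to an equidistribution problem for $E_7(\Q)\subset E_7(K)$, which we solve by the method of \cite{EMV,EMMV}. The argument loses powers of the discriminant of $K$, and this is why $\kappa$ must be large.

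There is also a cusp. Here we have no lattice points to count, so Davenport's lemma is unavailable. We replace it by a sequence of Hecke modifications, in the spirit of Langton's algorithm \cite{Lan}. The usual case analysis of weights is replaced by the isotropy of the global nilpotent cone. Finally, as in \cite{Th15}, we make the Selmer set small by imposing bad reduction at many primes.

\subsection{Organization of this paper}

In \S\ref{s2} we introduce the stacks of bundles. In \S\ref{s3} we attach a bundle to a 2-cover, and in \S\ref{s4} we construct its integral model. The cusp is treated in \S\ref{s5} and the main body in \S\ref{s6}. The main theorems are proved in \S\ref{s7}.

\subsection{Notation}

Let $U\cong\A^{15}$ be the space of ternary quartic forms, with discriminant $\Delta$. Let $U_q\cong\A^{10}$ be the subspace where $F(x,y,0)=q$. We put $d(q)=q(1,0)q(0,1)\operatorname{disc}(q)$. The group $A$ of substitutions $(x,y,z)\mapsto(x+az,y+bz,cz)$ acts on $U_q$.

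The integer $N_0$ is an absolute constant, divisible by all primes below $100$. We enlarge it as needed so that the finitely many constructions over $\Q$ in \S\S\ref{s3}, \ref{s4} and \ref{s6} spread out over $\Z[1/N_0]$. We let $\cQ$ be the scheme of binary quartics over $\Z[1/N_0]$ with $d$ invertible. Tangent spaces are taken relative to $\cQ$.

For a $\Q$-group $\mathbf H$ we write $[\mathbf H]=\mathbf H(\Q)\backslash\mathbf H(\A)$, with its Tamagawa measure. The letters $c$ and $C$ in estimates denote positive absolute constants.

\section{Parahoric bundles of type $E_7$}\label{s2}

Let $G$ be the split adjoint group of type $E_7$, with Lie algebra $\fg$ and simply connected cover $\Gs$. Let $\alpha_1,\dots,\alpha_7$ be the simple roots in Bourbaki's numbering, and let $\alpha_0$ be minus the highest root. Roots have norm $2$. The point $\omega_2^\vee/2$ is a vertex of the fundamental alcove. The connected centralizer of $\theta_0=\omega_2^\vee(-1)$ is $G_0\cong\SL_8/\mu_4$, with simple roots $\alpha_i$, $i\neq2$.

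Over $\cQ$, the divisor $D=\{q=0\}\subset\PP^1$ is \'etale, and is disjoint from $t_0=(1:0)$ and $t_1=(0:1)$. Two faces of the alcove determine a group scheme on $\PP^1$ which is parahoric along $D$ and $t_0$, and equal to $G$ elsewhere. Its stack of torsors is smooth and locally of finite type, with tangent complex $R\Gamma(\PP^1,\ad)[1]$; see \cite{He}. We name three of these stacks.
\begin{itemize}
\item $\cB$ uses the origin along both $D$ and $t_0$. It is the stack of $G$-bundles on $\PP^1$.
\item $\cM$ uses $\omega_2^\vee/2$ along $D$ and the origin at $t_0$.
\item $\cZ$ uses the whole alcove along both.
\end{itemize}
A fibre of $\cZ\to\cB$ parametrizes Borel reductions along $D\cup t_0$. A fibre of $\cZ\to\cM$ parametrizes a full flag in a $\PP^7$-bundle over $D$, together with a Borel reduction at $t_0$. In both cases we call the points of the fibre \emph{flags}. The hyperspecial vertex $\omega_7^\vee$ at $t_0$ gives a second flag bundle $\cZ\to\cB$. The two images of a point of $\cZ$ have different classes in $\pi_1(G)=\Z/2$.

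Let $\tau$ be the involution $w\mapsto-w$ of $E:w^2=q$. A point of $\cM$ is the same as a $\tau$-equivariant $G$-bundle on $E$ of local type $\theta_0$, together with a reduction to $G_0$ of the resulting $G^{\theta_0}$-torsor on $D$; see \cite{PaR}. In these terms the tangent complex is $R\Gamma(E,\ad)^\tau[1]$.

The stack $\cB$ is stratified by dominant cocharacters $\mu$, and the stratum $\mu$ has codimension $\sum_{\alpha>0}\max(0,\langle\alpha,\mu\rangle-1)$. Over a field of characteristic $0$, a bundle with a Borel reduction at one rational point is induced from $\cO(1)$ by some $\mu$ \cite{Gi}. Its automorphism group $A_\mu$ is an extension of a split Levi subgroup by a unipotent group.

A cotangent vector to $\cZ$ is a Higgs field. We call it nilpotent if it is nilpotent at the generic point of $\PP^1$.

\begin{lemma}\label{isotropic}
In characteristic $0$, the nilpotent Higgs fields form an isotropic substack of $T^*\cZ$.
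\end{lemma}
\begin{proof}
We recall Ginzburg's argument \cite{Gin,BKV}. A nilpotent field takes values in the nilradical of some Borel reduction over $\PP^1$. Consider the points of $\cZ$ equipped with such a reduction, of given degree and in given relative position to the flags. They form a smooth stack, and the field annihilates the image of its tangent space. Countably many such stacks suffice.
\end{proof}

We shall count points using the following presentation. On an open substack of finite type, choose $n$ large and let $V$ be the frame bundle of $H^0(nt_1,\ad)$. Then $V$ is smooth and quasi-projective over $\cQ$, and the substack is $[V/\GL_\ell]$ with $\ell=133n$. These presentations are compatible with the maps that change the faces.

\section{A morphism of stacks}\label{s3}

In this section we work over $\Q$. Let $U^\circ=\{d\Delta\neq0\}$, and let $\cN\to U^\circ$ be the stack of pairs $(F,C')$, where $C'$ is a 2-cover of $C=C_F$. It is a gerbe banded by $J[2]$. A point $P\in C$ determines the 2-cover with trivial fibre at $P$, so the universal curve maps to $\cN$.

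\subsection{Definition of the morphism}

Let $S$ be the surface $w^2=F$. It contains $E$, and $\tau$ extends to $S$ with fixed locus $C$. The lattice $\Lambda=K_S^\perp\subset\Pic S$ is an $E_7$ root lattice on which $\tau$ acts by $-1$. Restriction to $C$ identifies $\Lambda/2\Lambda^\vee$ with $J[2]$, compatibly with the pairings. The monodromy group of $\Lambda$ is the Weyl group, and it acts irreducibly on $J[2]$. For these facts see \cite[Ch.~IX]{DO} and \cite[\S3]{Th16}.

\begin{proposition}\label{morphism}
There is an \'etale morphism $m:[\cN/A]\to\cM$ over $\cQ$, injective on the band $J[2]$, such that the adjoint bundle of $m(F,C')$ on $E$ is geometrically
\[ (\ft\otimes\cO_E)\oplus\bigoplus_{\alpha\text{ a root}}\cO(\alpha)|_E,\qquad \ft=\Hom(\Lambda,\mathbb G_a). \]
\end{proposition}
\begin{proof}
The Poincar\'e bundle pulls back to a line bundle of class $2\Theta$ on $J$. Let $W$ be its space of sections, of rank $8$. The elements of order dividing $4$ in its theta group form an extension $\mathscr H$ of $J[2]$ by $\mu_4$. Squaring is a quadratic form on $\mathscr H/\pm1$. Each element of $J[2]$ has two lifts, on which this form takes different values. The same is true of $\Lambda/2\Lambda$, so the two quadratic spaces are canonically isomorphic.

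We can therefore apply the functorial construction of \cite{Lu} and \cite[\S2]{Th16} to $(\Lambda,\mathscr H)$. It gives an adjoint group $H$ of type $E_7$, a maximal torus $T$ with character group $\Lambda$, an involution $\theta$ inverting $T$, and an isomorphism $\fh^\theta\cong\mathfrak{sl}(W)$. The subgroup $J[2]\subset T[2]$ acts on $\mathfrak{sl}(W)$ by conjugation by $\mathscr H$.

Consider the $T$-torsors $\mathcal P$ on $S$ whose pushout by each $\beta\in\Lambda$ has class $\beta$, equipped with a lift of $\tau$ that inverts $T$. They form a gerbe banded by $T[2]$. Taking fixed points over $C$ identifies it with the gerbe of $T[2]$-torsors on $C$ that are geometrically induced from a 2-cover. Thus $C'$ determines such a $\mathcal P$. Form the $G$-bundle $\mathcal P\times^T\operatorname{Isom}(G,H)$, with $\tau$ acting on the second factor by $\theta$. Along $C$, the representation $W$ singles out a reduction to $G_0$, whose $\PP^7$-bundle is the twist of $\PP(W)$ by $C'$. We define $m(F,C')$ by restricting to $E$. The group $A$ fixes $E$ pointwise, so $m$ is $A$-invariant.

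No root is effective on $S$, so no root is trivial on $E$. The tangent space to $\cM$ at $m(F,C')$ is therefore $\Hom(\Lambda,H^1(E,\cO))$. On the other hand, $[U_q/A]$ classifies the surfaces $S$ with a given anticanonical copy of $E$ and a given class $K_S|_E$. Write $S$ as the blow-up of seven points on a plane cubic model of $E$. Its deformations of this kind are then the deformations of the homomorphism $\Pic S\to\Pic E$ which fix the image of $K_S$. They have the same tangent space, so $m$ is \'etale.
\end{proof}

In particular, the cotangent vectors to $\cM$ at $m(F,C')$ are the Higgs fields in $\ft\otimes H^0(E,\Omega^1)$, and they are all semisimple. Divide the coordinate volume form on $U_q$ at $F$ by $da\,db\,dc$. This gives a basis $\omega_F$ of the canonical bundle of $\cM$ at $m(F,C')$.

\subsection{Flags}

\begin{lemma}\label{flags}
If $C'$ has a point over a field $k$ of characteristic $0$, then $m(F,C')$ has a flag over $k$. If $C'\in\Sel_2(C_F)$, then $m(F,C')$ has a flag over $\Q$.
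\end{lemma}
\begin{proof}
Let $P\in C(k)$ lift to $C'$. The fibre of $C'$ at another point $P'$ is the Kummer class of $P'-P$. Kummer classes lift to the theta group \cite[\S4]{PR}, so the $\PP^7$-bundle splits at $P'$. This gives flags along $D$.

Our construction also gives a $G$-torsor on $\PP^2-C$. Restrict it to the generic line through $P$, and choose flags at the points where this line meets $C$. The torsor then extends to a $G$-bundle on the line, with a Borel reduction at $P$. It is therefore generically trivial. By specialization it has a Borel reduction at $t_0$.

The last assertion follows from the Hasse principle for flag varieties.
\end{proof}

Geometrically, the fibre of $\cZ\to\cM$ is the flag variety of $G_0^4\times G$. For a flag $z$ above $m=m(F,C')$, taking residues gives an exact sequence
\begin{equation}\label{residue}
0\to T_m^*\cM\to T_z^*\cZ\to\fn\to0,
\end{equation}
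where $\fn$ is the nilradical of the flag. Let $\Pi$ be a proper parabolic subgroup containing the flag, with nilradical $\fn_\Pi$. We call $\Pi$ \emph{special} if the nilpotent Higgs fields with residue in $\fn_\Pi$ form a variety of dimension at least $\dim\fn_\Pi$. This is a closed condition on $(m,\Pi)$.

\begin{proposition}\label{special}
There is a thin set $\Thin\subset U(\Q)$ such that, for $F\notin\Thin$ and any 2-cover $C'$ over $\Q$, the point $m(F,C')$ has no special parabolic subgroup defined over $\Q$.
\end{proposition}
\begin{proof}
Let $f$ be the dimension of the flag variety. Suppose that a generic $m$ has an $r$-dimensional family of special subgroups. Vary $m$, then $\Pi$, then the flag inside $\Pi$, and then the Higgs field. This gives a family of nilpotent cotangent vectors of dimension at least $7+r+f$. Lemma \ref{isotropic} forces $r=0$.

Over a dense open subset $U'\subset U^\circ$, the special subgroups therefore form a finite \'etale cover of $\cN$, and their $J[2]$-orbits form a finite \'etale cover of $U'$. Outside a thin set, every rational orbit lies on a component of degree one. On such a component, the stabilizer in $J[2]$ is invariant under monodromy. It is therefore $0$ or $J[2]$.

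If the stabilizer were $0$, the component would give a section of $\cN$ over $U'$. But a real quartic with no real points has no real 2-cover. Indeed, a 2-cover would make $\Pic^1$ divisible by $2$ in the 2-torsion group $H^1(\R,J)$, whereas $\Pic^1(\R)=\emptyset$ because the genus is odd \cite[\S2]{GH}.

So $\Pi$ is fixed by $J[2]$. Since $\mathscr H$ acts irreducibly on $W$, the subgroup $\Pi$ contains $G_0^4$. No root is trivial on $J[2]$, so the remaining factor of $\Pi$ is a proper parabolic subgroup containing $T$. Outside a thin set $T$ is anisotropic, and this subgroup cannot be rational.
\end{proof}

The stack $\cN$ is connected. One of the two maps $\cZ\to\cB$ therefore sends all flags above $\cN$ to the neutral component. Using that map, let $\cZ^\circ\subset\cZ$ be the locus where the $G$-bundle is trivial and its five Borel reductions are in general position. We take `general' to be strong enough that $\cZ^\circ$ is a scheme, the quotient of an open set of flags by a free action of $G$.

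Choose a homogeneous $A$-semi-invariant polynomial $\Delta'$ on $U$, divisible by $\Delta$ and prime to $d$, with the following properties wherever $d\Delta'\neq0$: the group $A$ acts freely, and some geometric flag above $m(F,C')$ lies in $\cZ^\circ$. This is possible because $m$ is \'etale and $A$ is split solvable. By Lemma \ref{flags} and \cite{CTO}, the flag bundle is Zariski locally trivial over the universal curve. Where $\Delta'\neq0$, it therefore has Zariski local sections lying in $\cZ^\circ$.

\section{Constructing integral models}\label{s4}

\begin{theorem}\label{integral}
There is an open substack of finite type in $\cM$ with the following property. Let $F\in U(\Z_p)$, with $\Delta(F)\neq0$ and $p\nmid N_0d(q)$. Suppose that $C_F$ is smooth modulo $p$ apart from at most one node, and let $C'$ be a 2-cover with a $\Q_p$-point. Then $m(F,C')$ extends to a $\Z_p$-point of this substack at which $\omega_F$ generates the canonical bundle.
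\end{theorem}

Smooth reduction is covered by spreading out. For nodal reduction we follow the strategy of \cite[\S5]{RT21}.

\subsection{The case of a simple zero of the discriminant}

\begin{lemma}\label{dvr}
Let $O$ be a complete discrete valuation ring of residue characteristic $0$. Let $F\in U(O)$, with $d$ a unit and $\Delta$ a uniformizer, and let $C'$ come from $P\in C_F(O)$. Then $m(F,C')$ extends over $O$ in such a way that $\omega_F$ is a generator. On the geometric special fibre of $E$, the adjoint bundle is an iterated extension of copies of $\cO_E$ and of the bundles $\cO(\beta)|_E$, $\beta$ a root.
\end{lemma}
\begin{proof}
Inertia acts on $\Lambda$ by reflection in the vanishing root $\alpha$. The image of $\alpha^\perp$ in $J[2]$ is the 2-torsion of the semi-abelian model of $J$. The bundle of class $2\Theta$ extends to that model, so inertia fixes the part of $\mathscr H$ above this subgroup.

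Let $\SL_2\subset H$ be the root subgroup for $\alpha$, and let $\mathrm{SO}_2$ be its $\theta$-fixed torus. An element of order $4$ in $\mathrm{SO}_2$ also induces the reflection. It differs from a generator of inertia by an element of $T[2]$ which is trivial on $\alpha$ and $\alpha^\perp$, hence by a power of $\alpha^\vee(-1)$. So inertia acts on $\fh$ through the subgroup of order $4$ in $\mathrm{SO}_2$.

Put $O'=O^{\rm sh}[\varpi]$, where $\varpi^4=\Delta$. Lurie's basis gives a reductive lattice $\fh_{O'}$. For exactly one of the two isomorphisms $\lambda:\Gm\to\mathrm{SO}_2$, inertia acts trivially on the reduction of $\fh'=\Ad\lambda(\varpi)\,\fh_{O'}$.

The torsor $\mathcal P$, rigidified at $P$, extends to the smooth locus of $S$ over $O^{\rm sh}[\varpi^2]$. On the resolved special fibre, $\pm\alpha$ is the class of the exceptional curve. This curve misses $E$ and $P$, so $\cO(\alpha)|_E$ is canonically trivial modulo $\varpi^2$. We may thus choose local trivializations of $\mathcal P|_E$ in which the transition functions $t$, and the functions describing $\tau$, satisfy $\alpha(t)\equiv1\bmod\varpi^2$. The weights of $\lambda$ on $\mathfrak{sl}_2$ are $0$ and $\pm2$. Hence such $t$ preserve $\fh'$. They act on its reduction through $\ker\alpha$ times a fixed unipotent subgroup of $\SL_2$.

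Gluing copies of $\fh'$ now gives an equivariant bundle over $O'$ whose special fibre has the stated form. It is independent of the choices made. Inertia acts on its special fibre by unipotent transformations of finite order, hence trivially. The bundle therefore descends to $O$.

It remains to compute $\det R\Gamma(E,\ad)^\tau$. Replacing $\fh_{O'}$ by $\fh'$ changes it by $\varpi^{\sum j\chi_j}$, where $\chi_j$ is the $\tau$-invariant Euler characteristic of the part of the special fibre of $\lambda$-weight $j$. An element of $T[2]$ with $\alpha=-1$ inverts $\lambda$. So $\chi_j=\chi_{-j}$, and we may compute with $\fh_{O'}$ instead. The complex is then
\[ \ft\otimes H^1(E,\cO)[-1]\ \oplus\bigoplus_{\text{roots }\beta/\pm1}R\Gamma(E,\cO(\beta)). \]
The deformation argument in Proposition \ref{morphism} applies to the simultaneous resolution of the node. It shows that the period map to $\Hom(\Lambda,\Pic^0E)$ is \'etale on the double cover of $[U_q/A]$ defined by $\sqrt\Delta$. Hence the summand $\beta=\alpha$ contributes a factor $\sqrt\Delta$, while the other roots contribute units. This matches the factor $\sqrt\Delta$ by which $\omega_F$ differs from a volume form on the double cover. So $\omega_F$ is a generator.
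\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{integral}]
Let $P\in C_F(\Z_p)$ lift to $C'$. We deform $(F,P)$ over $\Z_p[[u]]$, keeping $q$ fixed, so that $\Delta$ is square-free and prime to $p$. If $P$ avoids the node, add a multiple of $uz$ that vanishes at $P$ but not at the node. Otherwise, work in the chart $z=1$, put $P_u=P+uv$ for a general vector $v$, and use the form $F-F(P_u)z^4$.

By Lemma \ref{dvr}, the associated bundle extends over the punctured spectrum of $\Z_p[[u]]$. Let $\mathscr A$ be the reflexive extension of its adjoint bundle to $E\times\operatorname{Spec}\Z_p[[u]]$. The sequence $(p,u)$ is $\mathscr A$-regular, so $\mathscr A$ is flat over the base.

After an unramified extension, choose $M\in\Pic^0E$ whose reduction differs from $\cO_E$ and from every $\cO(\beta)|_E$. The complex $R\Gamma(\mathscr A\otimes M)$ is given by a square matrix. This matrix is invertible away from the closed point, so it is invertible. The closed fibre of $\mathscr A\otimes M$ therefore has no cohomology. It follows that this fibre is torsion-free and semistable, and that $\mathscr A$ is locally free.

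Since $\GL_{133}/G$ is affine, the $G$-structure extends by Hartogs' theorem. So do the action of $\tau$, the reduction to $G_0$, and the generator $\omega_F$. We now set $u=0$. Semistability shows that all the bundles obtained lie in one substack of finite type.
\end{proof}

\section{Counting points in the cusp}\label{s5}

\subsection{The family}\label{family}

Let $K_2=\Q_2[t]/(t^4+2t+2)$. This quartic field has Galois group $S_4$, so it has no intermediate subfield. Once and for all, we fix a closed box $\Omega_\infty\subset[-1,1]^{15}$ with non-empty interior, and non-empty compact open sets $\Omega_p\subset U(\Z_p)$ for $p\mid N_0$. On each of these sets we require that $d\Delta'\neq0$ and that $C_F$ has a point. We also require that $q$ has four real roots on $\Omega_\infty$, and that $q$ defines $K_2$ on $\Omega_2$.

Next, let $\Sigma_1$ be a finite set of primes not dividing $N_0$. For $p\in\Sigma_1$, choose a non-empty compact open set $\Omega_p$ on which $d$ is a unit, $\Delta'\neq0$, and $F\bmod p$ is not a cone. For every remaining prime, let $\Omega_p$ consist of the forms whose reduction satisfies three conditions:
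\begin{itemize}
\item the curve is smooth apart from at most one node;
\item $d$ and $\Delta'$ are not both zero;
\item $q$ is not a scalar multiple of a fourth power.
\end{itemize}
These conditions fail only in codimension at least $2$. We require every $\Omega_p$ to be stable under $A(\Z_p)$. Put $F^Y=F(x,y,z/Y)$, and define
\[ \Fam(X,Y)=\{F\in U(\Z): F^Y\in X\Omega_\infty,\ F\in\Omega_p\text{ for all }p\}. \]

Until \S\ref{s7} we work along a sequence of pairs $(X,Y)$ satisfying
\begin{equation}\label{sequence}
X\to\infty,\qquad\log X=o(\log Y).
\end{equation}
The form $q$ and all auxiliary data may vary arbitrarily along the sequence, so our estimates are uniform in them. Let $K$ be the totally real quartic field defined by $q$. Let $\Sigma$ consist of $\infty$, the primes in $\Sigma_1$, and the primes dividing $N_0d(q)$.

Let $L\gg\log Y$ be a parameter. A quantity is \emph{mild} if it is at most $e^{o(L)}$. The size of a point of an affine scheme over $\Q_\Sigma=\prod_{v\in\Sigma}\Q_v$, or over $\A$, is $\prod_v\max(1,|x|_v)$. For a general scheme of finite type we fix a finite affine cover and use the best chart at each place. A point is mild if its size is mild.

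By the Nullstellensatz, morphisms preserve mild points. Mild points have mild lifts through morphisms with Zariski local sections, and all their lifts through a proper morphism are mild. The point $q\in\cQ(\Q_\Sigma)$ and the discriminant of $K$ are mild. Hence the constants in Minkowski's theorems over $K$ are mild.

\subsection{Models and their mass}

Let $[V/\GL_\ell]$ be one of our substacks of finite type. A \emph{model} is a pair $x=(v,h)\in V(\Q)\times\GL_\ell(\A)$ above $q$, taken modulo $\GL_\ell(\Q)$, such that $h^{-1}v$ is integral outside $\Sigma$ and mild at $\Sigma$. The \emph{mass} of a set $\mathscr X$ of models is
\[ \int_{[\GL_\ell]}|\{v:(v,h)\in\mathscr X\}|\,dh. \]
A model makes the fibre of any vector bundle on the stack into a Euclidean lattice. Its degree, meaning minus the logarithm of its covolume, is well defined up to $o(L)$. We write $\deg^+$ for the largest degree of a sublattice, including the zero sublattice.

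Let $\aut(x)$ and $T_x$ be the kernel and cokernel of $\mathfrak{gl}_\ell\to T_vV$. We define
\[ \chi(x)=\deg T_vV,\qquad e(x)=\chi(x)+\deg^+T_x^*. \]
For a model $z$ in $\cZ$, the flags along $D$ and $t_0$ define two torsors under the maximal torus of $G$. The \emph{degree vector} $s=s(z)$ has one component for each of them. On each component, $\alpha(s)$ is the Arakelov degree, over $K$ or over $\Q$, of the line bundle attached to $-\alpha$.

\begin{lemma}\label{flagbound}
Take an adelic lattice for a split semisimple group over $k=\Q$ or $K$. The number of its rational flags with degree vector $s+O(1)$ is at most $\exp(\sum_{\alpha>0}|\alpha(s)|+o(L))$, uniformly in the lattice.
\end{lemma}
\begin{proof}
Let the adelic point $g$ define the lattice. Each such flag is represented by a rational element $\gamma$ with $\gamma^{-1}g=bak'$. Here $b$ is a mild element of the Borel subgroup, $a$ is a torus element at one real place depending only on $s$, and $k'$ lies in the maximal compact subgroup.

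Let $\mathbf K$ be the maximal compact subgroup at that real place, and let $\mathcal U$ be a fixed compact neighbourhood of the identity there. Attach to the flag the set $k'^{-1}(\mathbf K\cap a^{-1}\mathcal Ua)\subset\mathbf K$. It has volume $\gg\exp(-\sum|\alpha(s)|)$. If the sets attached to $\gamma_1$ and $\gamma_2$ meet, then $\gamma_1^{-1}\gamma_2$ is mild. The sets therefore overlap with mild multiplicity.
\end{proof}

In the next two propositions we are free to add finitely many fixed primes to $\Sigma$.

\begin{proposition}\label{base}
Let $e_0=O(L)$. Consider a set of models in a fixed substack of finite type in $\cB$. Suppose that each has a rational Borel reduction at $t_0$, and satisfies $e(x)\leq e_0$ and $\deg^+\aut(x)=O(L)$. Then the set has mass at most $\exp(e_0+o(L))$.
\end{proposition}
\begin{proof}
We may fix the splitting type $\mu$. The points $v$ then form a single orbit $\GL_\ell(\Q)v_\mu$, and the mass is the volume of a subset of $A_\mu(\Q)\backslash\GL_\ell(\A)$. We fibre this space over the stratum $V_\mu\subset V$ by the map $h\mapsto y=h^{-1}v_\mu$.

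Let $\sigma_v$ be the measure on $V_\mu(\Q_v)$ induced by the norm on the tangent bundle of $V$. Let $j_v(y)^{-1}$ be the product of the non-zero singular values of $\mathfrak{gl}_\ell\to T_yV$, and put $j=\prod j_v$. By the coarea formula, Haar measure equals
\[ j(y)\,e^{-\deg\aut(x)}\,da\prod_vd\sigma_v(y). \]
Here $da$ is right Tamagawa measure on $A_\mu$, and the usual convergence factors are understood. Additivity of degrees gives
\[ \log j-\deg\aut(x)=\chi(x)+\deg T_x^*\leq e_0. \]
It is therefore enough to show that $y$ and $a$ range over sets of mild volume.

The last inequality gives $\log j=O(L)$. If $y$ reduces to the boundary of $V_\mu$ at a prime $p\notin\Sigma$, then $j_p\geq p$. Projection to coordinate subspaces shows that each residue disc has $\sigma_p$-measure $O(p^{-\dim V_\mu})$. So these $y$ have measure $O(1/p)$. The other points have measure $1+O(p^{-2})$, once the convergence factor is included. The places in $\Sigma$ contribute a mild factor. The volume of the possible $y$ is thus at most a mild multiple of $\sum_{n\leq e^{O(L)}}C^{\omega(n)}/n=L^{O(1)}$.

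The same inequality gives $\deg\aut(x)\geq-O(L)$. Hence all successive minima of $\aut(x)$ are $e^{O(L)}$, and in a reduced basis its structure constants have height $e^{O(L)}$. The same height bound then holds for its nilradical, and for the weight spaces of the centre of the Levi quotient on the abelianized nilradical. These weight spaces therefore have degree $O(L)$. Their determinants span $X^*(A_\mu)\otimes\R$. For fixed $y$, the degree of $a$ is thus confined to a box of side $O(L)$, and $a$ ranges over a set of volume $L^{O(1)}$.
\end{proof}

The following result is our substitute for Davenport's lemma.

\begin{proposition}\label{walk}
Let $e_0=O(L)$. Consider a set of models in a fixed substack of finite type in $\cZ$, satisfying $\aut(z)=0$, $|s(z)|\leq L$ and $e(z)\leq e_0$. Then the set has mass at most $\exp(e_0+o(L))$.
\end{proposition}
\begin{proof}
We perform a bounded number of modifications, and suppress errors $o(L)$. After splitting into $L^{O(1)}$ subsets, we may treat each degree vector that occurs as constant.

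\emph{One step.} Choose one of $D$ and $t_0$, and a node $i\in\{0,\dots,7\}$. Passing to the $i$-th wall of the alcove makes $\cZ$ a $\PP^1$-bundle over $K$ or $\Q$. Let $x$ be the image of $z$. The relative tangent space at $z$ has degree $r=\alpha_i(s)$. This holds also for $i=0$, because the normal bundle of $D\cup t_0$ has degree $o(L)$.

If $r\leq0$, we do nothing. If $r>0$, we replace $z$ by a point $z'$ of the same fibre with $r'=\alpha_i(s(z'))$ minimal. Minkowski's theorem gives $r'\leq0$. Two distinct lines in a plane have non-zero determinant, which gives $r'\geq-r$. The characters orthogonal to $\alpha_i^\vee$ come from $x$, so
\begin{equation}\label{step}
s'=s-\tfrac12(r-r')\alpha_i^\vee,\qquad|s'|^2=|s|^2-\tfrac12(r^2-r'^2).
\end{equation}
The space $T_x^*$ embeds in both $T_z^*$ and $T_{z'}^*$, and $T_{z'}^*/T_x^*$ embeds in a line of degree $-r'$ over $K$ or $\Q$. Hence
\[ e(z')\leq e(x)\leq e(z)-r. \]
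Similarly, $\deg^+\aut$ increases by at most $r$. By Lemma \ref{flagbound}, the mass of the old set is at most $e^r$ times the mass of the new set. So the desired bound for the new set implies the desired bound for the old one.

\emph{One round.} For each closed Weyl chamber there is a word in the affine simple reflections with two properties. Its linear part takes the chamber to the dominant chamber. Moreover, starting from any $s$ in the chamber, each reflection is applied at a node where $\alpha_i(s)\geq0$. To find such a word, take a reduced expression for an element with the required linear part and a large translation part, chosen so that all its inversions have linear part positive on the chamber. A \emph{round} consists of the steps prescribed by this word, for the chamber that contains the current $s$.

Fix $\epsilon>0$. By \eqref{step}, one of the first $\lceil\epsilon^{-2}\rceil$ rounds decreases $|s|^2$ by at most $\epsilon^2L^2$. In that round, every step that is performed has $r+r'=O(\epsilon L)$. By induction along the word, $s$ stays within $O(\epsilon L)$ of its image under the exact reflections. We stop after that round, when $s$ is within $O(\epsilon L)$ of the dominant chamber. We do this for both $D$ and $t_0$.

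Finally, we forget the flags and pass to $\cB$. This decreases $e$ by at least $\sum_{\alpha>0}\alpha(s)$. By Lemma \ref{flagbound}, each fibre contains at most $\exp(\sum_{\alpha>0}\alpha(s)+O(\epsilon L))$ of our points. Proposition \ref{base} now bounds the original mass by $\exp(e_0+O(\epsilon L))$. Since $\epsilon$ is arbitrary, the result follows.
\end{proof}

\subsection{Cutting off the cusp}

Let $F\in\Fam(X,Y)$ and $C'\in\Sel_2(C_F)$. We give $m=m(F,C')$ a model as follows. Outside $\Sigma$ we use Theorem \ref{integral}. For each $v\in\Sigma$ we choose a point of $C_F(\Q_v)$ that lifts to $C'$, replacing $F$ by $F^Y$ at infinity. This is a mild point of the universal curve over $\{d\Delta'\neq0\}$, so its image has a mild lift to $V$.

The substitution $z\mapsto z/Y$ scales the volume form on $U_q$ by $Y^{-20}$, and the one on $A$ by $Y^{-2}$. Hence
\[ \chi(m)=(18+o(1))\log Y. \]
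By Lemma \ref{flags} and reduction theory, there is a rational flag $z$ above $m$ with $\alpha_i(s(z))\leq o(\log Y)$ for all simple roots of $G_0$ along $D$ and of $G$ at $t_0$. We fix such a flag, and call $|s(z)|$ the \emph{depth} of $m$.

\begin{theorem}\label{cusp}
Fix $\delta>0$. For given $q$, the number of points $m(F,C')$ with $F\notin\Thin$ and depth at least $\delta\log Y$ is at most $Y^{18-c\delta+o(1)}$.
\end{theorem}
\begin{proof}
Consider the points whose depth lies in $[L-1,L]$, where $L\geq\delta\log Y$. Some simple root as above has $\alpha_i(s)\leq-c_1L$, with $c_1>0$ absolute. Let $\Pi$ be the corresponding maximal rational parabolic subgroup. In \eqref{residue}, every quotient of $\fn$ has degree at least $-o(L)$, and every non-zero quotient of $\fn_\Pi$ has degree at least $c_1L/4-o(L)$.

Fix a small $\eta>0$. Let $W_0\subset T_z^*$ be the span of the lattice vectors of length at most $e^{-\eta L}$. The coefficients of the characteristic polynomial of a Higgs field are homogeneous functions of the field. They are integral outside $\Sigma$ and have mild norm at $\Sigma$. By the product formula, they vanish on all bounded integer combinations of these short vectors. So $W_0$ consists of nilpotent fields.

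The elements of $T_m^*$ are semisimple, so $W_0$ injects into $\fn$. By Proposition \ref{special}, its image does not contain $\fn_\Pi$. Therefore
\[ \deg^+T_z^*\leq\deg W_0+O(\eta L)\leq\deg\fn-c_1L/4+O(\eta L). \]
We also have $\chi(z)=\chi(m)-\deg\fn+o(L)$. For small $\eta$ it follows that $e(z)\leq\chi(m)-c_1L/8$.

Each $z$ has an automorphism group of bounded order, and so contributes models of mass at least $e^{-o(L)}$. We apply Proposition \ref{walk} and sum over $L$.
\end{proof}

\section{Counting points in the main body}\label{s6}

From now on $L=\log Y$. The constants implied by $\ll$, $\gg$ and $\asymp$ are absolute. In particular, they do not depend on $\Sigma_1$.

\subsection{Flags and bundles}

Let $\mathbf H=\Res_{K/\Q}H_1\times\Gs$, where $H_1$ is $\SL_8$ or $\Gs$. A function on $[\mathbf H]$ is \emph{mild} if its supremum, its Lipschitz constant at infinity and its level are all mild. The simple factors of $\mathbf H$ have rank $7$. Matrix coefficients on $L^2_0([\mathbf H])$ therefore decay at a rate independent of $K$, by strong approximation and \cite{Oh}.

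Near a mild point of a smooth variety, the inverse function theorem holds on a product of balls over $\Sigma$ whose radii $r_v$ have $\prod r_v^{-1}$ mild. On such a product, a given invertible function has constant absolute value at the finite places, and varies by a factor of at most $2$ at infinity. We call these products \emph{small balls}, and shrink them as needed.

Let $\Phi$ be a small ball in the flag variety of $\mathbf H$. Choose mild trivializations on $\Phi$ of the line bundles attached to the roots. They define a volume form on $\Phi$. They also define the degree vector $s(g,\xi)$ of a rational flag $\xi$, whenever $g\in\mathbf H^{\rm ad}(\A)$ and $g^{-1}\xi\in\Phi$. Write $\Ht(s)$ for the corresponding anticanonical height. For a box $I$ of fixed size, put
\[ \Psi(g)=|\{\xi:g^{-1}\xi\in\Phi,\ s(g,\xi)\in s+I\}|,\qquad
\mathfrak r=\bigl(\operatorname*{res}_{s=1}\zeta_K^\Sigma\cdot\operatorname*{res}_{s=1}\zeta^\Sigma\bigr)^7. \]
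The superscript means that the Euler factors in $\Sigma$ are omitted.

\begin{lemma}\label{mean}
\begin{enumerate}
\item For every $g$, we have $\int_{[\mathbf H]}\Psi(hg)\,dh\asymp\mathfrak r\Ht(s)\vol(\Phi)$.
\item Given a mild bound for the size of $g$, there is $s=o(L)$ such that $\Psi(g)\gg\mathfrak r\Ht(s)\vol(\Phi)$ for all such $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), unfold to the Borel subgroup, as in the computation of Peyre's constant \cite{Pe}. In both cases the maximal torus is $(\Res_{K/\Q}\Gm\times\Gm)^7$, which accounts for $\mathfrak r$. The remaining Euler factors outside $\Sigma$ are $1+O(p^{-2})$.

For (2), shrink $\Phi$ at infinity and shrink $I$. We may then bound $\Psi(g)$ below by the integral of the shrunken counting function against a mild bump function $\psi$ of integral $1$. Unfolding expresses this integral through the averages $\int_{[\mathbf U]}\psi(uab)\,du$. Here $\mathbf U$ is a maximal unipotent subgroup, $b$ is mild, and $a$ is a real torus element determined by $s$. Thickening $[\mathbf U]$ along the opposite Borel subgroup turns these averages into matrix coefficients. They therefore equal $1$, up to a mild multiple of $\exp(-c\min_{\alpha>0}\alpha(s))$. We can make this error $o(1)$ while keeping $s=o(L)$.
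\end{proof}

Fix a substack of finite type in $\cB$ that contains the images of all flags above the substack of Theorem \ref{integral}. For $p\notin\Sigma$, a \emph{based bundle} $b_p$ is a $\Z_p$-point of this substack, with a trivialization over $\Q_p$ that is integral along $t_0$.

Let $\vartheta$ be the section of the anticanonical bundle of $\cB$ given by $\det R\Gamma(\ad(-t_0))$. It is invertible on the locus of trivial bundles. For a collection $b=(b_p)$, trivial at almost all $p$, the anticanonical height is $\Ht(b)=\prod|\vartheta(b_p)|_p^{-1}$.

The neutral component of $\cB$ has one stratum of codimension $1$, given by the highest coroot. We call $b_p$ \emph{simple} if it meets this stratum transversally. Let $n(b)$ be the product of the primes at which $b$ is simple.

\begin{lemma}\label{based}
For $B\geq Y$, the number of $b$ with $\Ht(b)\leq B$ is $\ll B\prod_{p\in\Sigma}(1-1/p)$. All but $O(B^{1-c})$ of them satisfy $n(b)\geq B^{1/72}$.
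\end{lemma}
\begin{proof}
A slice transverse to the stratum is induced from the universal extension $0\to\cO(-1)\to\mathscr E_u\to\cO(1)\to0$ through a root subgroup $\SL_2$. We have $\fg=\mathfrak{sl}_2\oplus\mathfrak{so}_{12}\oplus(2\otimes32)$. So $\vartheta$ vanishes to order $4+32=36$, and a simple $b_p$ has height $p^{36}$.

By change of variables on the open orbit of $V$, the sum of $\Ht(b_p)^{-1}$ over the based forms of a set of bundles is the $p$-adic volume of that set. Here the trivial bundle has volume $1$. The group $A_\mu$ for our stratum has one-dimensional central torus in its Levi quotient, so the simple bundles have volume $p^{-1}+O(p^{-2})$. There are thus $p^{35}(1+O(1/p))$ simple $b_p$.

The other non-trivial bundles have volume $O(p^{-2})$. The section $\vartheta\bmod p$ has bounded multiplicity, so $\int|\vartheta|_p^{-3\eta}\ll1$ for some absolute $\eta>0$. H\"older's inequality gives $\sum\Ht(b_p)^{-1+\eta}\ll p^{-4/3}$ for these bundles.

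It follows that only $O(B^{1-\eta/4})$ collections have a non-simple part of height greater than $B^{1/4}$. For the others we sum over $n(b)$ prime to $\Sigma$, using that $\prod_{p\in\Sigma}p$ is mild. This gives both assertions.
\end{proof}

A based bundle lifts to $\Gs$. The restriction of $b$ to $D\cup t_0$ is therefore described by an element $h_b\in\Gs(\A_K)\times\{1\}$, trivial at $\Sigma$. At a simple prime, the family $\mathscr E_u$ shows that the lattices along $D$ differ from the lattice at $t_0$ by a highest coroot. Their stabilizer in $\Gs(\Z_p)$ thus reduces into a proper parabolic subgroup. Let $\mathcal U$ be a standard compact neighbourhood of $1$ in $\Gs(\A_K)\times\Gs(\A)$. For the diagonal copy of $\Gs(\A)$ we obtain
\begin{equation}\label{leaf}
\vol\bigl(\Gs(\A)\cap h_b\,\mathcal U\,h_b^{-1}\bigr)\ll n(b)^{-1}.
\end{equation}

\subsection{Equidistribution}

Now take $H_1=\Gs$. Let $\mu_b$ be the probability measure on the translate $[\Gs]h_b\subset[\mathbf H]$ of the diagonal. The next proof follows \cite{EMV,EMMV}. Their theorems do not apply as stated, since $K$ varies and the diagonal is not geometrically maximal. Our choice of $K_2$ takes the place of maximality.

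\begin{theorem}\label{equi}
If $n(b)\geq Y^{1/10}$ and $f$ is mild, then $\mu_b(f)-\int_{[\mathbf H]}f\to0$.
\end{theorem}
\begin{proof}
Write $\mu=\mu_b$ and $[\mathbf H]=\mathcal X_1\times\mathcal X_2$. The projection of $\mu$ to $\mathcal X_2$ is Haar measure.

\emph{Step 1: no mass escapes.} A point of $\mathcal X_1$ defines a lattice of mild covolume in $\fg(\R)^4$, on which the trace of the Killing form is integral. A subspace stable under the diagonal $\Gs(\R)$ has the form $\fg(\R)\otimes W'$. The trace form is non-degenerate on it, so any rational such subspace has covolume $\gg1$. Fix a one-parameter unipotent subgroup of the diagonal. For $\mu$-almost every point, it stabilizes no other rational subspace.

By \cite[Theorem 5.2]{KM} and the ergodic theorem, the lattices with a non-zero vector shorter than $\epsilon$ have $\mu$-measure $O(\epsilon^c)$. So the injectivity radius is at least $e^{-o(L)}$ on a set of $\mu$-measure $1-o(1)$. We call this set the thick part.

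\emph{Step 2: extra invariance.} We argue on $\mathcal X_1\times\mathcal X_2$ or on $\mathcal X_1$. In the first case the 2-adic Lie algebra is $\fg\otimes(K_2\times\Q_2)$, and we put $M=K_2\times0$. In the second it is $\fg\otimes K_2$, and we let $M$ be the trace-zero part of $K_2$. In both cases $\fg\otimes M$ is a complement to the diagonal.

Fix finitely many conjugates $\mathbf e$ of a root vector which span $\fg(\Q_2)$, and put $u_{\mathbf e}(t)=\exp(t\mathbf e)$. Choose constants $\eta_1\ggg\eta_2\ggg\eta_3>0$, with $\eta_1$ small. Let $\mathcal F$ be the set of translates of $f$ by 2-adic elements of size at most $Y^{\eta_3}$. It has $Y^{O(\eta_3)}$ elements. We claim that there are $\mathbf e$ and $\nu\in M$, with $|\nu|\asymp1$, such that
\begin{equation}\label{invariance}
\mu(u_{\mathbf e}(\nu)f')=\mu(f')+O(Y^{-\eta_3})\qquad\text{for all }f'\in\mathcal F.
\end{equation}

Choose $n$ with $2^n\asymp Y^{\eta_2}$, and put $I_j=2^{-j}(1+2^n\Z_2)$. Call $x$ generic if the average of $f'(xu_{\mathbf e}(t))$ over $t\in I_j$ is within $Y^{-\eta_2}$ of $\mu(f')$, for all $f'\in\mathcal F$, all $\mathbf e$, and all $j$ with $2^j\geq Y^{\eta_1/3}$. By decay of matrix coefficients, each such average has variance at most $Y^{O(\eta_2)}2^{-cj}$. The generic points therefore have $\mu$-measure $1-o(1)$.

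Cover the thick part by $Y^{O(\eta_1)}$ balls, of radius $\rho=Y^{-\eta_1}$ at $2$ and $\infty$, and of the level of $f$ elsewhere. One of these balls contains generic points of total measure at least $Y^{-O(\eta_1)}$. Write its 2-adic coordinate as $\exp(r)h$, with $r\in\fg\otimes M$ and $h$ diagonal. An element of $\Gs(K)$ that lies in $\Gs(\Q_2)$ lies in $\Gs(\Q)$. Hence the points of our orbit with a given value of $r$ lie on a single local leaf. By \eqref{leaf}, they have measure $O(Y^{-1/10})$.

The measure $\mu$ is invariant in $h$. Fubini's theorem therefore gives two generic points with the same $h$ and different $r$. Their 2-adic displacement is $\exp(w)$, where $0<|w|\ll\rho$, and the diagonal component of $w$ is $O(\rho|w|)$. We have
\[ \Ad(u_{\mathbf e}(-t))w=w-t[\mathbf e,w]+t^2\lambda_{\mathbf e}(w)\mathbf e, \]
where $\lambda_{\mathbf e}$ is a non-zero multiple of the Killing pairing with $\mathbf e$. Choose $\mathbf e$ with $|\lambda_{\mathbf e}(w)|\asymp|w|$, and choose $j$ with $4^j|w|\asymp1$. For all $t\in I_j$, the right-hand side is $\nu\mathbf e+O(Y^{-\eta_2})$, for a single $\nu\in M$ with $|\nu|\asymp1$. Comparing the averages at our two generic points proves \eqref{invariance}.

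\emph{Step 3: generation.} Any word of bounded length in $u_{\mathbf e}(\pm\nu)$ and mild diagonal elements changes $\mu(f)$ by $o(1)$. Conjugation gives the root elements $u_\alpha(a\nu)$, for all roots $\alpha$ and all mild $a\in\Q_2$. Commutators then give $u_\alpha(a\nu^i)$ for $1\leq i\leq4$.

After passing to a subsequence, there are two cases. In the first, the distance from $\nu$ to $\Q_2$ is at least $e^{-o(L)}$. Since $K_2$ has no intermediate field, $\nu,\dots,\nu^4$ is then a basis of $K_2$ with mild inverse. Our words thus include every mild element of $\Gs(K_2)$. In the second case the distance is at most a fixed negative power of $Y$. We may then replace $\nu$ by an element of $\Q_2$, and we obtain every mild element of $\Gs(\Q_2)\times1$. Only the first case can occur when $\nu$ has trace zero.

\emph{Step 4: averaging.} Apply Steps 2 and 3 on $\mathcal X_1\times\mathcal X_2$. In both cases, mild elements of $1\times\Gs(\Q_2)$ change $\mu(f)$ by $o(1)$. Average $f$ over a large mild double coset of $\Gs(\Z_2)$. This preserves the Lipschitz constant and does not increase the level. The spectral gap therefore makes the average uniformly close to $\int_{\mathcal X_2}f$ on the thick part. By Step 1, we may take the complement of the thick part to have measure $o(\|f\|_\infty^{-1})$.

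We have reduced to the case where $f$ is a function on $\mathcal X_1$. Apply Steps 2 and 3 on $\mathcal X_1$, and average in the same way over a large mild double coset in $\Gs(K_2)$. This proves the theorem.
\end{proof}

We may multiply $f$ by any mild constant. The error in Theorem \ref{equi} is therefore smaller than the reciprocal of any mild quantity.

\subsection{The count}

Let $\fB=\prod_{v\in\Sigma}\fB_v$ be a seven-dimensional small ball in $U_q(\Q_\Sigma)$, transverse to the $A$-orbits and centred at a point of $X\Omega_\infty\times\prod_{p\in\Sigma}\Omega_p$. Lift it to the universal curve. Then $\fB$ parametrizes quartics together with soluble local 2-covers. We measure it using $\omega_F$. Put $\Gamma=\prod_{p\in\Sigma}J(\Q_p)[2]$, which is constant on $\fB$.

We say that $(F,C')$ \emph{belongs to} $\fB$ if its localizations, with $F^Y$ in place of $F$ at infinity, are carried into $\fB$ by elements of $A(\Z_p)$ and a bounded element of $A(\R)$.

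\begin{theorem}\label{bulk}
The number of points $m(F,C')$ of depth $o(L)$, with $(F,C')$ belonging to $\fB$, is
\[ \ll Y^{18}\,\frac{\vol(\fB)}{|\Gamma|}\prod_{p\in\Sigma}(1-1/p). \]
\end{theorem}
\begin{proof}
By the end of \S\ref{s3}, there is a small ball $\Phi$ of flags such that $\fB\times\Phi$ maps isomorphically onto an open set $\fB'\subset\cZ^\circ(\Q_\Sigma)$. Points of $\cZ^\circ$ have no automorphisms, so we may assume that the translates of $\Phi$ by $\Gamma$ are disjoint. Trivialize the root line bundles on $\fB'$, and give $\fB'$ the product volume form. We count flags in two ways.

First, each of our points $m$ has depth $o(L)$, so its lattice is represented by a mild adelic element. Apply Lemma \ref{mean}(2), with $H_1=\SL_8$, to each translate of $\Phi$. We obtain $s=o(L)$ such that each $m$ gives
\begin{equation}\label{lower}
\gg|\Gamma|\,\mathfrak r\Ht(s)\vol(\Phi)
\end{equation}
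points $z\in\cZ^\circ(\Q)\cap\fB'$. These come with integral models outside $\Sigma$, and have degree vector $s+O(1)$. By Theorem \ref{integral}, their anticanonical height is $\asymp Y^{18}\Ht(s)$.

Second, each such $z$ is a $G(\Q)$-orbit of rational flags $\xi$ in the trivial bundle. Lift $\fB'$ to a slice in the flag variety for $H_1=\Gs$. Thicken the slice by a small ball $\mathcal U_0\subset G(\Q_\Sigma)$, to obtain a set $\Phi'$. We normalize its volume form so that $\vol(\Phi')\asymp\vol(\mathcal U_0)\vol(\fB')$. Let $\Ht'(s)$ be the resulting anticanonical height of the flags. The underlying $G$-bundle of $z$ then has height $\ll B$, where
\[ B=Y^{18}\Ht(s)/\Ht'(s)=Y^{18+o(1)}. \]
Consider the $g\in G(\A)$ which satisfy $g^{-1}\xi\in\Phi'$ and which trivialize the model along $t_0$ outside $\Sigma$. They form a set of volume $\asymp\vol(\mathcal U_0)$, and each of them defines a collection $b$ of based bundles. So the number of points $z$ is
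\[ \ll\frac1{\vol(\mathcal U_0)}\sum_{\Ht(b)\ll B}\int_{[G]}\Psi'(gh_b)\,dg, \]
where $\Psi'$ is the counting function for $\Phi'$.

Haar measure on $[G]$ is, up to a constant, an average of translates of Haar measure on $[\Gs]$ by elements of $G(\widehat\Z)$. These elements permute the collections $b$. By Lemma \ref{flagbound}, a slightly larger smoothing of $\Psi'$ is mild. The $O(B^{1-c})$ exceptional $b$ of Lemma \ref{based} are therefore negligible. For the other $b$, cover $\Phi'$ by small balls and apply Theorem \ref{equi} and Lemma \ref{mean}(1). The integral is $\ll\mathfrak r\Ht'(s)\vol(\Phi')$.

By Lemma \ref{based}, the number of points $z$ is thus
\[ \ll\mathfrak r\,Y^{18}\Ht(s)\vol(\fB)\vol(\Phi)\prod_{p\in\Sigma}(1-1/p). \]
Dividing by \eqref{lower} gives the theorem.
\end{proof}

\section{The main theorem}\label{s7}

For a smooth quartic over $\Q_p$, let $\rho_p(F)$ be the number of its soluble 2-covers divided by $|J(\Q_p)[2]|$. The soluble 2-covers correspond to the classes of points of $C_F(\Q_p)$ modulo $2J(\Q_p)$. So $\rho_p\leq1$ when $p$ is odd. Write $\bar\rho_p$ for the mean of $\rho_p$ on $\Omega_p$.

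\begin{theorem}\label{average}
There is an absolute constant $C_0$ such that, for every family as in \S\ref{family} and every sequence satisfying \eqref{sequence},
\[ \limsup\frac1{|\Fam(X,Y)|}\sum_{F\in\Fam(X,Y)-\Thin}|\Sel_2(C_F)|\leq C_0\prod_{p\in\Sigma_1}\bar\rho_p. \]
\end{theorem}
\begin{proof}
Fix $q$. We first show that each $m$ arises from $O(Y^2)$ pairs $(F,C')$. Where $\Delta'\neq0$, the morphism of Proposition \ref{morphism} is representable and quasi-finite. So $m$ arises from a bounded number of $A(\Q)$-orbits.

Suppose that $(a,b,c)\in A(\Q)$ carries one member $F=q+zf_3+\cdots$ of the family to another, and let $p\nmid N_0$. By symmetry we may assume that $c\in\Z_p$. The new coefficient of $z$ is $cf_3+aq_x+bq_y$. Since $q_x$ and $q_y$ are independent modulo $p$, we get $a,b\in\Z_p$. The new form is not a cone modulo $p$, so $c$ is a unit. At primes dividing $N_0$, the element $(a,b,c)$ lies in a fixed compact set. At infinity we then have $a,b=O(Y)$. This leaves $O(Y^2)$ possibilities.

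Let $\Omega_p(q)=\Omega_p\cap U_q$. The group $A(\Z_p)$ has volume $1-1/p$ and acts freely on this set. We can therefore choose balls $\fB_p$ that represent all its orbits and all their soluble 2-covers, with
\[ (1-1/p)\sum_{\fB_p}\frac{\vol(\fB_p)}{|J(\Q_p)[2]|}=\int_{\Omega_p(q)}\rho_p. \]
At infinity, balls of total volume $O(X^{10})$ suffice.

Apply Theorem \ref{cusp} with $\delta$ tending to $0$ sufficiently slowly, and apply Theorem \ref{bulk} to the remaining points. The contribution of $q$ to the sum is
\[ \ll X^{10}Y^{20}\Bigl(\prod_{p\in\Sigma_1}\int_{\Omega_p(q)}\rho_p+o(1)\Bigr). \]
Summing over $q$ gives $\ll X^{15}Y^{20}(\prod_{p\in\Sigma_1}\int_{\Omega_p}\rho_p+o(1))$.

On the other hand, Ekedahl's sieve is valid in any boxes whose sides all tend to infinity \cite[\S3]{Po}. It gives $|\Fam(X,Y)|\gg X^{15}Y^{20}\prod_{p\in\Sigma_1}\vol(\Omega_p)$. The theorem follows.
\end{proof}

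\begin{lemma}\label{local}
For every sufficiently large prime $p$, there is a set $\Omega_p$, of the kind allowed at primes of $\Sigma_1$, on which $C_F(\Q_p)\neq\emptyset$ and $\rho_p\leq1/4$.
\end{lemma}
\begin{proof}
Take two conjugate smooth conics over $\F_{p^2}$ that meet in four $\F_p$-rational points. For large $p$ we can choose coordinates in which their union has $d\neq0$. The four nodes impose independent conditions on quartics. We can therefore lift the union to a form $F$ with $\Delta'(F)\neq0$, whose nodes have thicknesses $2,1,1,1$. Let $\Omega_p$ be the $A(\Z_p)$-saturation of a small compact open neighbourhood of $F$.

The regular model has one extra component, a conic above the first node. The smooth $\F_p$-points of the special fibre all lie on this conic, away from two conjugate points. They are therefore the points of a one-dimensional torus $T_1$. In particular, $C_F(\Q_p)\neq\emptyset$.

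The identity component of the special fibre of the N\'eron model is a three-dimensional torus $T_3$. Frobenius acts on its characters by $-1$, so $|J(\Q_p)[2]|\geq8$. The class of a difference of two $\Q_p$-points modulo $2J(\Q_p)$ is determined by its reduction in $T_3(\F_p)/2$. The Abel--Jacobi map $T_1\to T_3$ is a pointed morphism of tori, and hence a homomorphism. Since $T_1(\F_p)$ is cyclic, at most two classes occur.
\end{proof}

\begin{theorem}\label{main}
For every $\epsilon>0$ there are a family as in \S\ref{family} and constants $\kappa_\epsilon,c_\epsilon>0$ with the following property. Suppose that $X\geq\kappa_\epsilon$ and $Y\geq X^{\kappa_\epsilon}$. Then:
\begin{enumerate}
\item $\Fam(X,Y)$ contains a proportion at least $c_\epsilon$ of the integral forms with $|a_{ijk}|\leq XY^k$;
\item every curve in $\Fam(X,Y)$ is smooth and everywhere locally soluble;
\item a proportion at least $1-\epsilon$ of these curves have $\Sel_2(C_F)=\emptyset$, and so fail the Hasse principle.
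\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\Sigma_1$ and the sets $\Omega_p$ by Lemma \ref{local}, with $C_04^{-|\Sigma_1|}<\epsilon/2$. Local solubility holds by construction at $\infty$, at the primes of $\Sigma_1$, and at the primes dividing $N_0$. At any other prime the reduction is geometrically irreducible and $p>100$. The Weil bound and Hensel's lemma then give a point. This proves (2).

Along any sequence satisfying \eqref{sequence}, Ekedahl's sieve gives (1), with a constant independent of the sequence. The thin set $\Thin$ has density zero in any boxes whose sides tend to infinity, by the usual congruence sieve. So Theorem \ref{average} gives (3) for all but finitely many terms of the sequence.

Suppose that no $\kappa_\epsilon$ had the required property. Then for each $n$ we could choose a counterexample with $X\geq n$ and $Y\geq X^n$. These counterexamples would form a sequence satisfying \eqref{sequence}, which is a contradiction.
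\end{proof}

Taking $\epsilon=1/2$ and $Y=X^\kappa$ proves Theorem \ref{intro1}.

\end{document}
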